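\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\hph}{\widehat\varphi}
\newcommand{\ch}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title{Small gaps of $\beta$-ensembles at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smallest gaps of the circular $\beta$-ensemble (C$\beta$E) are asymptotically Poisson for every real $\beta>0$, as conjectured by Feng and Wei. For the sizes of the gaps, the error in total variation is $O(n^{-\min\{1,2/(\beta+1)\}})$, and this order is optimal for all $\beta\ge1$. In particular, the exact orders for COE, CUE and CSE are $n^{-1}$, $n^{-2/3}$ and $n^{-2/5}$. We also obtain the Poisson limit, for every $\beta>0$, for the Gaussian $\beta$-ensemble and for log-gases on the line in a general potential. The main step is to resample one gap with its midpoint fixed, which reduces the problem to a law of large numbers.
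\end{abstract}

\maketitle

\section{Introduction}

The smallest gaps between random eigenvalues were first understood for determinantal point processes, in the works of Vinson \cite{V}, Soshnikov \cite{So} and Ben Arous--Bourgade \cite{BB}. For CUE and GUE they have order $n^{-4/3}$ and form a Poisson process in the limit. Figalli--Guionnet \cite{FG} extended this to several-matrix models. Bourgade \cite{B} and Landon--Lopatto--Marcinek \cite{LLM} proved comparison theorems for Wigner matrices.

Beyond the determinantal case, Feng--Wei \cite{FW} proved the Poisson limit for C$\beta$E when $\beta$ is a positive integer, and conjectured it for all $\beta>0$. They regard a small gap as a particle of charge $2$ and estimate the partition function of the resulting two-component gas. On the line, this method requires exact computations. They were carried out for GOE by Feng--Tian--Wei \cite{FTW}, who also proposed the problem for general $\beta$ and general potentials, and for GSE by Feng--Li--Yao \cite{FLY}.

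In this paper we prove the conjecture of \cite{FW}, find the rate of convergence, and treat log-gases on the line for all $\beta>0$. We need no asymptotics for partition functions with more than one multiple charge.

Recently, Assiotis--Najnudel \cite{AN} obtained uniform bounds for the joint moments of the C$\beta$E characteristic polynomial, and Chhaibi--M\'eliot--Najnudel--Nikeghbali \cite{CMNN} proved their Fisher--Hartwig asymptotics for all $\beta>0$. Combined with the scheme of \cite{FW}, these results should give another proof of Theorem \ref{thm1} below. They do not give the sharp rate of Theorem \ref{thm2} or the result on the line, and we do not use them.

\subsection{Main results}
Fix $\beta>0$. The C$\beta$E is the law on $\mathbb T^n$, $\mathbb T=\R/2\pi\mathbb Z$, with density
\[
\frac1{Z_n}\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta .
\]
Let $\theta_{(1)}<\dots<\theta_{(n)}$ be the ordered angles and $\theta_{(n+1)}=\theta_{(1)}+2\pi$. Put
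\[
\gamma=\frac1{\beta+1},\qquad
A_\beta=\frac{(\beta/2)^\beta\,\Gamma(1+\beta/2)^3}{2\pi\,\Gamma(1+\beta)\Gamma(1+3\beta/2)},\qquad
\chi^{(n)}=\sum_{i=1}^n\delta_{\left(n^{1+\gamma}(\theta_{(i+1)}-\theta_{(i)}),\,\theta_{(i)}\right)}.
\]
Convergence of point processes means convergence in distribution for the vague topology.

\begin{thm}\label{thm1}
For every $\beta>0$, $\chi^{(n)}$ converges to the Poisson process on $[0,\infty)\times\mathbb T$ with intensity $A_\beta u^\beta\,du\,d\theta/2\pi$.
\end{thm}

For $T>0$, let $\eta_n$ be the point process of those normalized gaps $n^{1+\gamma}(\theta_{(i+1)}-\theta_{(i)})$ which lie in $[0,T]$. Let $\Pi$ be the law of the Poisson process on $[0,T]$ with intensity $\lambda(du)=A_\beta u^\beta du$, and put
\[
r_n=n^{-\min\{1,\,2/(\beta+1)\}}.
\]

\begin{thm}\label{thm2}
For every $\beta>0$ and $T>0$ there is $C$ such that
\[
d_{TV}(\mathrm{Law}(\eta_n),\Pi)\le Cr_n .
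\]
If $\beta\ge1$, there is also $c>0$ such that $d_{TV}(\mathrm{Law}(\eta_n),\Pi)\ge cr_n$ for all large $n$.
\end{thm}

We know of no earlier determination of this rate, even for CUE. For $\beta<1$ we do not prove that the bound $n^{-1}$ is optimal. Note also that Theorem \ref{thm2} concerns the sizes of the gaps and not their positions. The following consequence is immediate.

\begin{cor}\label{cor1}
Let $t_k$ be the $k$-th smallest gap and $\tau_k=n^{1+\gamma}(\gamma A_\beta)^\gamma t_k$. For all $\beta>0$, $k\ge1$ and $T>0$, uniformly over Borel sets $A\subset[0,T]$,
\[
\PP(\tau_k\in A)=\int_A\frac{\beta+1}{(k-1)!}\,x^{k(\beta+1)-1}e^{-x^{\beta+1}}dx+O(r_n).
\]
\end{cor}

Next consider points $x_1<\dots<x_n$ on the line with density proportional to
\begin{equation}\label{line}
\prod_{j<k}|x_j-x_k|^\beta\prod_je^{-\beta nV(x_j)/2},\qquad V\in C^2(\R),\quad\liminf_{|x|\to\infty}\frac{V(x)}{\log|x|}>2 .
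\end{equation}
Let $(s_j)$ be the sequence of gaps of the $\Sine$ process \cite{VV,KS} of intensity one, under its Palm measure. We assume the following averaged form of bulk universality.

\medskip\noindent
\textbf{(U)} The equilibrium measure has a bounded density $\rho$, and for all $m\ge1$ and $G\in C_c(\R\times(0,\infty)^m)$, in probability,
\[
\frac1n\sum_{i=1}^{n-m}G\big(x_i,n(x_{i+1}-x_i),\dots,n(x_{i+m}-x_{i+m-1})\big)\to\int\E\,G\Big(x,\frac{s_1}{\rho(x)},\dots,\frac{s_m}{\rho(x)}\Big)\rho(x)\,dx .
\]

Property (U) is known for all $\beta>0$ under the standing assumptions (H1)--(H6) of Lebl\'e--Serfaty \cite{LS}. These cover $V(x)=x^2/2$ and the regular analytic potentials with one or several cuts. Indeed, let $\Sigma$ be the support of $\rho$. By \cite[Theorem 1]{LS} and the uniqueness theorem of Erbar--Huesmann--Lebl\'e \cite{EHL}, the average over $x\in\Sigma$ of the Dirac masses at $(x,\{n(x_j-x)\}_j)$ converges in probability to the law of $(x,\mathcal C)$, where $x$ is uniform on $\Sigma$ and $\mathcal C$ is $\Sine$ with intensity $\rho(x)$. One obtains (U) by testing against the bounded continuous function
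\begin{equation}\label{test}
(x,\mathcal C)\mapsto\sum_{z\in\mathcal C}\kappa(z)\,G(x,\text{the $m$ gaps following }z),\qquad\kappa\in C_c(\R),\quad\int\kappa=1 .
\end{equation}

\begin{thm}\label{thm3}
Let $\beta>0$ and assume \eqref{line} and \textup{(U)}. Then $\sum_{i=1}^{n-1}\delta_{(n^{1+\gamma}(x_{i+1}-x_i),\,x_i)}$ converges to the Poisson process on $[0,\infty)\times\R$ with intensity
\[
\frac{A_\beta}{2\pi}\,(2\pi\rho(x))^{\beta+2}\,u^\beta\,du\,dx .
\]
In particular, for the Gaussian $\beta$-ensemble, $V(x)=x^2/2$, the intensity is $\frac{A_\beta}{2\pi}(4-x^2)_+^{1+\beta/2}u^\beta\,du\,dx$.
\end{thm}

No neighbourhood of the edges is excluded. The proof also shows that all particles lie in a fixed compact set with probability tending to one. Hence the $k$-th smallest gap of the whole configuration has the limit law of Corollary \ref{cor1}, with $A_\beta$ replaced by $(2\pi)^{\beta+1}A_\beta\int\rho^{\beta+2}$.

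\subsection{Gaps and conditional densities}
We use common notation for the two models. On the circle, choose $x_1$ uniformly among the particles, label the others counterclockwise, and set $x_{i+n}=x_i+2\pi$. Indices are taken modulo $n$, and $|i-k|$ is the cyclic distance. On the line, the index of a gap runs from $1$ to $n-1$, and terms involving nonexistent indices are omitted. Write $\ch t=2|\sin(t/2)|$ on the circle and $\ch t=|t|$ on the line. Define
\[
g_i=n(x_{i+1}-x_i),\qquad y_i=\frac{x_i+x_{i+1}}2,\qquad
a_{ik}=\frac1{4n^2\ch{y_i-x_k}^2}\quad(k\ne i,i+1),\qquad Q_i=\sum_ka_{ik}.
\]
On the circle, $x_1$ is uniform on $\mathbb T$ and independent of $(g_i)$, and the law of $(g_i)$ is invariant under cyclic shifts. In both models,
\begin{equation}\label{Qlow}
4Q_i\ge4a_{i,i+2}\ge(g_i+g_{i+1})^{-2}.
\end{equation}

Let $\F_i$ be generated by $y_i$ and the positions $x_k$, $k\ne i,i+1$, and let $p_i(u)$ be the conditional density of $g_i$ given $\F_i$. For a finite family $a=(a_k)$ of positive numbers put
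\[
W_a(u)=\prod_k(1-a_ku^2)_+^\beta,\qquad\Psi(a)=\Big(\int_0^\infty u^\beta W_a(u)\,du\Big)^{-1},
\]
with $\Psi=0$ for the empty family. The central objects of the paper are
\[
\ph_i=\Psi(a_i),\quad\text{where }a_i=(a_{ik})_k,\qquad\text{and}\qquad\Phi=\sum_i\ph_i .
\]
Throughout,
\[
b=\frac{\beta+1}2,\qquad\alpha=\min\{1,b\}>\frac12,\qquad\ep=Tn^{-\gamma}.
\]
Thus $\ep^{\beta+1}=T^{\beta+1}/n$ and $\ep^{2\alpha}=T^{2\alpha}r_n$. We assume that $n$ is large. The constants $c,C>0$ may depend on $\beta$, $T$ and $V$, and $\|\cdot\|_p$ is the norm of $L^p(\PP)$.

\subsection{Strategy and key lemmas}
When two neighbours move apart symmetrically, the first order effect of the other particles cancels. We will see that $p_i(u)$ is close to $\ph_iu^\beta$, with a relative error of order $Q_iu^2$. So $\ph_i$ is the rate at which the $i$-th gap becomes small, and a Poisson limit should follow from a law of large numbers for these rates. The first lemma makes this precise.

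\begin{lem}\label{crit}
In either model, suppose that:
\begin{enumerate}
\item[(a)] for each $T$, $\ \sup_{0<u\le\ep}|u^{-\beta}p_i(u)-\ph_i|\le C(1+Q_i)^b\big(\min\{1,\ep^2Q_i\}+o(1)\big)$, where $o(1)$ is deterministic and uniform in $i$;
\item[(b)] $\frac1n\sum_i\E Q_i^p\le C$ for some $p>b$;
\item[(c)] there is a finite measure $\mu$ such that $\frac1n\sum_if(y_i)\ph_i\to\int f\,d\mu$ in probability for all continuous $f$ with compact support.
\end{enumerate}
Then $\sum_i\delta_{(n^\gamma g_i,\,x_i)}$ converges to the Poisson process with intensity $u^\beta du\,\mu(dx)$.
\end{lem}

For C$\beta$E the hypotheses will follow from the next two lemmas.

\begin{lem}\label{mom}
For C$\beta$E,
\[
\PP(g_1+g_2\le t)\le Ct^{3\beta+2},\qquad\|a_{ik}\|_{2b}\le C|i-k|^{-2},\qquad\E\ph_i=A_\beta+O(1/n).
\]
Moreover $\|Q_i\|_{2b}\le C$ and $\|\ph_i\|_2\le C$.
\end{lem}

\begin{lem}\label{var}
For C$\beta$E and any real numbers $c_i$,
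\[
\Var\Big(\sum_ic_i\ph_i\Big)\le C\sum_ic_i^2,\qquad\Var(x_{i+1}-x_1)\le\frac Cn\quad(1\le i\le n).
\]
\end{lem}

By Lemma \ref{var}, $\Phi/n$ fluctuates on the scale $n^{-1/2}$, and a direct use of Stein's method would give an error of that order. To reach $n^{-1}$ we apply the method a second time, with a function of $\Phi$ as a weight. For this we need to know that resampling one gap changes $\Phi$ only by $O(1)$, even when the gap is forced to be small.

\begin{lem}\label{infl}
For C$\beta$E there are $\F_i$-measurable variables $\Phi_i$ and variables $\Delta_i$ such that
\[
\ph_{i-1}+\ph_i+\ph_{i+1}\le\Phi-\Phi_i\le\Delta_i,\qquad\E[\ph_i\Delta_i]\le C,\qquad\E[\Delta_i\one_{g_i\le\ep}]\le C/n .
\]
\end{lem}

The other term in the rate, $n^{-2/(\beta+1)}$, comes from the quadratic correction to the repulsion $u^\beta$. For the correlation functions of $\Sine$, that correction is studied in \cite{Fa}.

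On the line there is no exact formula behind (b). We prove it by an inequality of Bernstein type for weighted polynomials, and we deduce (c) from (U), reading off the constant from the circle.

Several ideas are borrowed. Merging close particles into one multiple charge, and the resulting estimate of clusters in Section \ref{s:mom}, come from \cite{FW}; see \cite{FTW} for the line. The convexity of the energy has been used to control gaps in \cite{BEY} and, through the Brascamp--Lieb inequality on the circle, in \cite{Bo}. The form of Stein's method that we use is that of Barbour--Brown \cite{BaB}.

\section{Integral inequalities}

\subsection{The function $\Psi$}
Let $\nu_a$ be the probability measure with density $\Psi(a)u^\beta W_a(u)$ on $(0,\infty)$.

\begin{lem}\label{psi}
Let $Q=\sum_ka_k>0$. The following hold with constants depending only on $\beta$.
\begin{enumerate}
\item[(i)] $1-CQu^2\le W_a(u)\le e^{-\beta Qu^2}$ and $cQ^b\le\Psi(a)\le CQ^b$. Hence $\nu_a$ has density at most $CQ^bu^\beta e^{-\beta Qu^2}$, and $\int u^2d\nu_a\le C/Q$.
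\item[(ii)] $\Psi$ is $C^1$, $\partial_k\Psi\ge0$, and $\sum_ka_k\partial_k\Psi=b\Psi$.
\item[(iii)] If $a'$ is obtained from $a$ by deleting terms with sum $q$, then $0\le\Psi(a)-\Psi(a')\le Cq^\alpha Q^{b-\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have
\[
(1-Qu^2)_+\le\prod_k(1-a_ku^2)_+\le e^{-Qu^2},\qquad(1-t)_+^\beta\ge1-\max\{1,\beta\}t .
\]
This gives the bounds on $W_a$, and integration gives the rest of (i).

The derivative of $(1-a_ku^2)_+^\beta$ in $a_k$ is nonpositive and has an integrable singularity in $u$, so $\Psi$ is $C^1$ and nondecreasing. Rescaling $u$ shows that $\Psi$ is homogeneous of degree $b$. Thus (ii) is Euler's identity.

In (iii), the lower bound holds because $W_a\le W_{a'}$. If $q\ge Q/2$, the upper bound follows from (i). Otherwise let $a''$ be the deleted family. By (i),
\[
1-\frac{\Psi(a')}{\Psi(a)}=\int(1-W_{a''})\,d\nu_{a'}\le Cq\int u^2d\nu_{a'}\le C\frac qQ\le C\Big(\frac qQ\Big)^\alpha .\qedhere
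\]
\end{proof}

\subsection{The conditional density on the circle}

\begin{lem}\label{dens}
For C$\beta$E we have $p_i(u)=\hph_iu^\beta w_i(u)$ on $(0,2\pi n)$, where $\hph_i$ is the normalizing factor and
\[
w_i(u)=\Big(\frac{\sin(u/2n)}{u/2n}\Big)^\beta W_{a_i}(v(u)),\qquad v(u)=4n\sin\frac u{4n}.
\]
The function $w_i$ is nonincreasing, $1-CQ_iu^2\le w_i(u)\le1$, and $|\hph_i/\ph_i-1|\le C/n$. Consequently,
\begin{equation}\label{perr}
|u^{-\beta}p_i(u)-\ph_i|\le C\ph_i\big(\min\{1,Q_iu^2\}+1/n\big).
\end{equation}
\end{lem}

\begin{proof}
If $g_i=u$, the two particles are at $y_i\pm u/2n$, and their order among the others is preserved exactly when $\ch{u/2n}<\min_k\ch{y_i-x_k}$. The formula for $p_i$ then follows from the identity $\ch{t+s}\ch{t-s}=|\ch t^2-\ch s^2|$. Both factors of $w_i$ are nonincreasing. Since $a_{ik}\ge1/16n^2$, we have $Q_i\ge c/n$. The bounds on $w_i$ now follow from Lemma \ref{psi}(i) and $v(u)\le u$.

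Changing the variable from $u$ to $v$ gives
\[
\frac{\ph_i}{\hph_i}=\int_0^{4n}\Big(1-\frac{v^2}{16n^2}\Big)^{(\beta-1)/2}\nu_{a_i}(dv).
\]
On $(0,2n)$ the integrand is $1+O(v^2/n^2)$, and $n^{-2}\int v^2d\nu_{a_i}\le C/(n^2Q_i)\le C/n$. On $(2n,4n)$ the density of $\nu_{a_i}$ is at most $C/(Q_iv^3)\le C/n^2$, while the integrand has Lebesgue integral $O(n)$. Hence $\ph_i/\hph_i=1+O(1/n)$.
\end{proof}

\section{Proof of Lemma \ref{crit}}

\subsection{Resampling one gap}
Fix $T$, and let
\[
\xi_i=(n^\gamma g_i,y_i),\qquad\Xi=\sum_j\one_{g_j\le\ep}\,\delta_{\xi_j},\qquad\Xi_i=\sum_{j:\,|j-i|>1}\one_{g_j\le\ep}\,\delta_{\xi_j}.
\]
Note that $\Xi_i$ is $\F_i$-measurable. We introduce three error terms:
\begin{gather*}
R_1=\sum_i\PP(g_i\le\ep,\ g_{i+1}\le\ep),\qquad R_2=\sum_i\E\int_0^\ep|p_i(u)-\ph_iu^\beta|\,du,\\
R_3=\frac1n\sum_{|i-j|\le1}\E[\ph_i\one_{g_j\le\ep}].
\end{gather*}

\begin{lem}\label{mecke}
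Let $f$ be a measurable function of a point and a configuration, and let $\zeta_i$ be $\F_i$-measurable, with $|f|\le1$ and $|\zeta_i|\le1$. Then
\[
\sum_i\E\big[\zeta_i\one_{g_i\le\ep}f(\xi_i,\Xi-\delta_{\xi_i})\big]=\frac1n\sum_i\E\Big[\zeta_i\ph_i\int_0^Tf((t,y_i),\Xi)\,t^\beta dt\Big]+O(R_1+R_2+R_3).
\]
\end{lem}

\begin{proof}
On the left, replace $\Xi-\delta_{\xi_i}$ by $\Xi_i$; the total error is at most $4R_1$. Conditioning on $\F_i$, the $i$-th term becomes
\[
\E\Big[\zeta_i\int_0^\ep f((n^\gamma u,y_i),\Xi_i)\,p_i(u)\,du\Big].
\]
Replace $p_i(u)$ by $\ph_iu^\beta$, with total error at most $R_2$, and substitute $t=n^\gamma u$. Finally replace $\Xi_i$ by $\Xi$, with total error at most $CR_3$.
\end{proof}

\subsection{Convergence of the Laplace functional}
Assume (a)--(c), and let $I$ be a uniformly random index, independent of the particles. By (b) and Lemma \ref{psi}(i), the variables $(1+Q_I)^b$ and $\ph_I$ are uniformly integrable as $n$ varies. Together with (a), this gives $R_2\to0$ and $\sum_j\PP(g_j\le\ep)\le C$. So the probability that one of $g_{I-1},g_I,g_{I+1}$ is at most $\ep$ is $O(1/n)$, and $R_3\to0$. By \eqref{Qlow} and Markov's inequality, $R_1\le Cn\ep^{2p}\to0$, because $2p>\beta+1$.

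Let $h\ge0$ be continuous with compact support, and choose $T$ so that $h(t,y)=0$ for $t\ge T$. For $0\le s\le1$ put
\[
L_n(s)=\E e^{-s\Xi(h)},\qquad f_s(y)=\int_0^Th(t,y)e^{-sh(t,y)}t^\beta dt .
\]
Apply Lemma \ref{mecke} with $\zeta_i=1$ to the bounded function $(\xi,\Xi)\mapsto h(\xi)e^{-sh(\xi)}e^{-s\Xi(h)}$. By uniform integrability the convergence in (c) holds in $L^1$, so
\[
-L_n'(s)=\E\Big[e^{-s\Xi(h)}\,\frac1n\sum_if_s(y_i)\ph_i\Big]+o(1)=L_n(s)\int f_s\,d\mu+o(1).
\]
The error tends to zero for each $s$ and is bounded uniformly in $s$ and $n$. Since $L_n(0)=1$,
\[
L_n(1)\to\exp\Big(-\int_0^1\!\!\int f_s\,d\mu\,ds\Big)=\exp\Big(-\iint(1-e^{-h(t,y)})\,t^\beta dt\,\mu(dy)\Big).
\]
This is the Laplace functional of the required Poisson process. Since $|y_i-x_i|\le\ep/n$ when $g_i\le\ep$, we may replace $y_i$ by $x_i$. \qed

\section{No successive small gaps}\label{s:mom}

In this section and the next two we work with C$\beta$E.

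\subsection{Proof of Lemma \ref{mom}}
Let
\[
Z_{n,k}=\int_{\mathbb T^{n-k+1}}\prod_{j<l\le n-k}\ch{\theta_j-\theta_l}^\beta\prod_{j\le n-k}\ch{\theta_j-y}^{k\beta}\,d\theta\,dy .
\]
The Morris integral \cite[(4.4)]{For}, which is valid for all $\beta>0$, gives (see \cite[Section 2]{FW})
\[
\frac{Z_{n,k}}{Z_n}=\frac{(2\pi)^{1-k}\Gamma(1+\beta/2)^k}{\Gamma(1+k\beta/2)}\prod_{j=1}^{k-1}\frac{\Gamma(1+j\beta/2)\,\Gamma(1+(n+j)\beta/2)}{\Gamma(1+(k+j)\beta/2)\,\Gamma(1+(n-j)\beta/2)}.
\]
By Stirling's formula,
\begin{equation}\label{morris}
Z_{n,2}/Z_n=A_\beta n^\beta(1+O(1/n)),\qquad Z_{n,3}/Z_n\le Cn^{3\beta}.
\end{equation}

H\"older's inequality and rotation invariance bound the three-point correlation function at $(z_1,z_2,z_3)$ by
\[
n^3\frac{Z_{n,3}}{2\pi Z_n}\prod_{j<l}\ch{z_j-z_l}^\beta .
\]
Integrating over $z_1<z_2<z_3\le z_1+t/n$, we get
\[
n\,\PP(g_1+g_2\le t)\le Cn^{3+3\beta}(t/n)^{3\beta+2},
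\]
which is the first claim. Since $4b=2\beta+2<3\beta+2$, it implies $\E(g_1+g_2)^{-4b}\le C$.

Let $\ell^+_{ik}$ and $\ell^-_{ik}$ be $n$ times the lengths of the counterclockwise and clockwise arcs from $y_i$ to $x_k$. Then
\begin{equation}\label{arcs}
\tfrac14(\ell^\pm_{ik})^{-2}\le a_{ik}\le C\big((\ell^+_{ik})^{-2}+(\ell^-_{ik})^{-2}\big).
\end{equation}
If $k=i+1+m$ with $1\le m\le n-2$, then $2\ell^+_{ik}\ge g_i+\dots+g_{i+m}$. This sum contains $\lceil m/2\rceil$ disjoint pairs of consecutive gaps. By the convexity of $t^{-4b}$ and cyclic invariance,
\[
\E(\ell^+_{ik})^{-4b}\le Cm^{-4b}\,\E(g_1+g_2)^{-4b}\le Cm^{-4b}.
\]
The same bound holds for $\ell^-_{i,i-m}$. Hence $\|a_{ik}\|_{2b}\le C|i-k|^{-2}$. Summing over $k$ gives $\|Q_i\|_{2b}\le C$, and then $\|\ph_i\|_2\le C$ by Lemma \ref{psi}(i).

Finally, the density of the variables generating $\F_i$ is obtained by integrating out $g_i$, and this produces the factor $1/\hph_i$. Multiplying by $\hph_i$ cancels that factor and leaves the Boltzmann weight with a double charge at $y_i$. There are $n(n-1)$ ordered pairs of particles, and the rescaling of the gap contributes $n^{-\beta-1}$. Therefore
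\[
\E\sum_i\hph_i=n(n-1)\,n^{-\beta-1}Z_{n,2}/Z_n=nA_\beta(1+O(1/n)).
\]
By cyclic invariance and Lemma \ref{dens}, $\E\ph_i=A_\beta+O(1/n)$. \qed

\subsection{Proof of Lemma \ref{infl}}
Fix $i$. Call a random variable \emph{increasing} if it is a nondecreasing function of $g_i$ when the variables generating $\F_i$ are fixed. For $|j-i|>1$ let $\ph_j^{(i)}=\Psi((a_{jk})_{k\ne j,j+1,i,i+1})$, and set
\[
\Phi_i=\sum_{j:\,|j-i|>1}\ph_j^{(i)} .
\]
This variable is $\F_i$-measurable, and $\Phi-\Phi_i\ge\ph_{i-1}+\ph_i+\ph_{i+1}$ by Lemma \ref{psi}(iii). We will bound each term of $\Phi-\Phi_i$ by an increasing variable.

Let $|j-i|>1$ and $q_j=a_{ji}+a_{j,i+1}$. By Lemma \ref{psi}(iii),
\[
\ph_j-\ph_j^{(i)}\le Cq_j^\alpha Q_j^{b-\alpha}.
\]
The function $\ch t^{-2}$ is convex on $(0,2\pi)$, and $x_i,x_{i+1}$ move symmetrically about $y_i$. So $q_j$ is increasing. Since $Q_j-q_j$ is $\F_i$-measurable, $Q_j$ is increasing too. By H\"older's inequality and Lemma \ref{mom},
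\[
\|q_j^\alpha Q_j^{b-\alpha}\|_2\le\|q_j\|_{2b}^\alpha\|Q_j\|_{2b}^{b-\alpha}\le C|i-j|^{-2\alpha}.
\]
These norms are summable in $j$, because $2\alpha>1$.

The term $\ph_i$ is $\F_i$-measurable, hence increasing. For $\ph_{i+1}$, note that
\[
\ell^-_{i+1,i}\ge\tfrac12\ell^+_{i,i+2},\qquad\ell^-_{i+1,k}\ge\ell^-_{ik}\quad(k\ne i,i+1,i+2).
\]
Thus \eqref{arcs} gives
\[
\ph_{i+1}\le CQ_{i+1}^b\le C(Q_i+S)^b,\qquad S=\sum_{k\ne i+1,i+2}(\ell^+_{i+1,k})^{-2}.
\]
When $g_i$ grows, $y_{i+1}$ moves counterclockwise, $x_i$ moves clockwise, and the other particles occurring in $S$ stay fixed. Hence $S$ is increasing. Also $S\le4Q_{i+1}$, so $\|(Q_i+S)^b\|_2\le C$. The term $\ph_{i-1}$ is treated symmetrically.

Let $\Delta_i$ be the sum of all these bounds. It is increasing and $\|\Delta_i\|_2\le C$, so $\E[\ph_i\Delta_i]\le C$. A nondecreasing and a nonincreasing function of one real variable are negatively correlated. Therefore, by Lemma \ref{dens},
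\[
\E[\Delta_i\one_{g_i\le\ep}\mid\F_i]\le\E[\Delta_i\mid\F_i]\;\PP(g_i\le\ep\mid\F_i)\le\frac Cn\,\E[\ph_i\Delta_i\mid\F_i].
\]
Taking expectations completes the proof. \qed

\section{Proofs of Lemma \ref{var} and Theorem \ref{thm1}}

\subsection{Proof of Lemma \ref{var}}
We use the Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} in the following form. Let a probability measure on an open convex set have density proportional to $e^{-H}$, where $H$ is $C^2$ with positive definite Hessian. Then every $C^1$ function $F$ in $L^2$ satisfies
\[
\Var F\le\E\sup_{v\ne0}\frac{dF(v)^2}{\operatorname{Hess}H(v,v)} .
\]
We apply it on the simplex of gaps, with $H=-\beta\sum_{j<k}\log\ch{x_j-x_k}$. A tangent vector is a displacement $(v_1,\dots,v_n)$ of the particles, modulo constants, and
\[
\operatorname{Hess}H(v,v)=\frac\beta2\sum_iB_i^2,\qquad B_i=\Big(\sum_{k\ne i}\frac{(v_i-v_k)^2}{\ch{x_i-x_k}^2}\Big)^{1/2}.
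\]
For $k\ne i,i+1$, the triangle inequality shows that $\ch{x_i-x_k}$ and $\ch{x_{i+1}-x_k}$ are at most $2\ch{y_i-x_k}$. Hence
\[
|d\log a_{ik}(v)|=\Big|\cot\frac{y_i-x_k}2\Big|\,\Big|\frac{v_i+v_{i+1}}2-v_k\Big|\le\frac{|v_i-v_k|+|v_{i+1}-v_k|}{\ch{y_i-x_k}}\le2(B_i+B_{i+1}).
\]
By Lemma \ref{psi}(ii), $|d\ph_i(v)|\le2b\,\ph_i(B_i+B_{i+1})$. The Cauchy--Schwarz inequality now gives
\[
\Big(\sum_ic_i\,d\ph_i(v)\Big)^2\le C\Big(\sum_ic_i^2\ph_i^2\Big)\operatorname{Hess}H(v,v).
\]
The first claim follows because $\E\ph_i^2\le C$.

For the second, $|v_{i+1}-v_1|\le\sum_jB_jg_j/n$, so $\Var(x_{i+1}-x_1)\le Cn^{-2}\sum_j\E g_j^2$. The law of $g_j$ is a marginal of a log-concave measure, hence is log-concave on $(0,\infty)$. Thus $\E g_j^2\le C(\E g_j)^2=4\pi^2C$. \qed

\subsection{Proof of Theorem \ref{thm1}}
We check the hypotheses of Lemma \ref{crit}. Condition (a) follows from \eqref{perr}, and (b) holds with $p=2b$ by Lemma \ref{mom}.

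Let $f$ be continuous on $\mathbb T$ and put $c_i=f(x_1+2\pi i/n)$. Since $\E(x_{i+1}-x_1)=2\pi i/n$, Lemma \ref{var} shows that $y_i-x_1-2\pi i/n\to0$ in probability, uniformly in $i$. As $\|\ph_i\|_2\le C$,
\[
\frac1n\sum_i(f(y_i)-c_i)\ph_i\to0\quad\text{in }L^1 .
\]
Now condition on $x_1$, which is independent of the gaps. By Lemmas \ref{mom} and \ref{var}, $\frac1n\sum_ic_i(\ph_i-A_\beta)\to0$ in $L^2$. Finally $\frac1n\sum_ic_i\to\int f\,d\theta/2\pi$. So (c) holds with $\mu=A_\beta\,d\theta/2\pi$. \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{The upper bound}
We first estimate the errors in Lemma \ref{mecke}. By Lemma \ref{mom},
\begin{equation}\label{R1}
R_1\le Cn\ep^{3\beta+2}\le Cn^{-(2\beta+1)/(\beta+1)}\le C/n .
\end{equation}
By \eqref{perr}, the inequality $\min\{1,t\}\le t^\alpha$, and $b+\alpha\le2b$,
\[
R_2\le C\big(\ep^{2\alpha}\,\E Q_1^{b+\alpha}+1/n\big)\le Cr_n .
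\]
Since $\ph_i\le\Delta_j$ for $|i-j|\le1$, Lemma \ref{infl} gives $R_3\le C/n$.

Put $Y=\Phi/(nA_\beta)-1$. By Lemmas \ref{mom} and \ref{var},
\begin{equation}\label{Y}
|\E Y|+\E Y^2\le C/n .
\end{equation}
Let $\omega:\R\to[-1,1]$ be $1$-Lipschitz. Apply Lemma \ref{mecke} with
\[
\zeta_i=\omega\big(\Phi_i/(nA_\beta)-1\big)
\]
and with a function $f$ that depends only on the sizes of the gaps. We have $|\zeta_i-\omega(Y)|\le C\Delta_i/n$. By Lemma \ref{infl}, replacing $\zeta_i$ by $\omega(Y)$ changes the two sides by at most
\[
\frac Cn\sum_i\E[\Delta_i\one_{g_i\le\ep}]+\frac C{n^2}\sum_i\E[\ph_i\Delta_i]\le\frac Cn .
\]
Thus, uniformly over measurable $f$ with $|f|\le1$,
\begin{equation}\label{wm}
\E\Big[\omega(Y)\sum_{t\in\eta_n}f(t,\eta_n-\delta_t)\Big]=\E\Big[\omega(Y)(1+Y)\int f(t,\eta_n)\,\lambda(dt)\Big]+O(r_n).
\end{equation}

We now recall Stein's equation for $\Pi$ \cite{BaB}. Let $P_s$ be the semigroup of the process on finite configurations in which points are born with intensity $\lambda$ and die at rate one. For a bounded measurable $F$ put
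\[
f(t,\eta)=\int_0^\infty\big(P_sF(\eta+\delta_t)-P_sF(\eta)\big)\,ds,\qquad F^*(\eta)=\int f(t,\eta)\,\lambda(dt).
\]
The extra point survives until time $s$ with probability $e^{-s}$. Hence $|f|\le2\|F\|_\infty$ and $\|F^*\|_\infty\le C\|F\|_\infty$. Moreover,
\[
F(\eta)-\Pi F=\sum_{t\in\eta}f(t,\eta-\delta_t)-F^*(\eta).
\]
Inserting this in \eqref{wm}, we get
\begin{equation}\label{stein}
\E\big[\omega(Y)(F(\eta_n)-\Pi F)\big]=\E\big[\omega(Y)\,Y\,F^*(\eta_n)\big]+O(r_n\|F\|_\infty).
\end{equation}

Let $|F|\le1$. With $\omega\equiv1$, \eqref{stein} reads
\[
\E F(\eta_n)-\Pi F=\E[YF^*(\eta_n)]+O(r_n).
\]
Next take $\omega(y)=\max\{-1,\min\{1,y\}\}$, for which $|\omega(y)-y|\le y^2$ and $|\omega(y)y|\le y^2$. By \eqref{Y}, $\E\omega(Y)=O(1/n)$ and
\[
\E[YF^*(\eta_n)]=\E\big[\omega(Y)(F^*(\eta_n)-\Pi F^*)\big]+O(1/n).
\]
Apply \eqref{stein} again, with $F^*$ in place of $F$. It bounds the last expectation by $C\,\E Y^2+Cr_n\le Cr_n$. Hence $|\E F(\eta_n)-\Pi F|\le Cr_n$ uniformly over $|F|\le1$, which is the upper bound.

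\subsection{The lower bound}
Let $\beta\ge1$, so that $r_n=n^{-2\gamma}$. Let $h=1$ on $[0,2^{-\gamma}T]$ and $h=-1$ on $(2^{-\gamma}T,T]$; then $\int h\,d\lambda=0$. Define $F(\eta)=h(t)$ if $\eta=\delta_t$ is a single point, and $F(\eta)=0$ otherwise. Then $|F|\le1$ and $\Pi F=0$, so it suffices to prove $\E F(\eta_n)\ge cr_n$.

The first step in the proof of Lemma \ref{mecke} gives
\begin{equation}\label{low}
\E F(\eta_n)=\sum_i\E[\one_{\Xi_i=0}\,J_i]+O(R_1),\qquad J_i=\int_0^\ep h(n^\gamma u)\,p_i(u)\,du .
\end{equation}
Here $R_1=o(r_n)$ by \eqref{R1}. With $\ep'=2^{-\gamma}\ep$, Lemma \ref{dens} and $\int h\,d\lambda=0$ give
\[
J_i=\hph_i\int_0^\ep h(n^\gamma u)\,u^\beta\big(w_i(u)-w_i(\ep')\big)\,du .
\]
The integrand is nonnegative because $w_i$ is nonincreasing. In particular $J_i\ge0$.

Fix $K$, and call $i$ \emph{good} if $(16\pi)^{-2}\le Q_i\le K$. For good $i$ and large $n$ we have $\hph_i\ge c$ and $w_i(\ep'/2)\ge1/2$. We also have
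\[
\frac{w_i(\ep')}{w_i(\ep'/2)}\le\exp\Big(-\beta Q_i\big(v(\ep')^2-v(\ep'/2)^2\big)\Big)\le e^{-c\ep^2},
\]
because $(1-x)/(1-y)\le e^{-(x-y)}$ for $0\le y\le x<1$. Keeping only $u\le\ep'/2$ in the integral, we obtain
\[
J_i\ge c\,\ep^{\beta+3}\ge c\,r_n/n\qquad\text{for good }i .
\]

Since $\sum_i(g_i+g_{i+1})=4\pi n$, at least half of the indices satisfy $g_i+g_{i+1}\le8\pi$. For these, $Q_i\ge(16\pi)^{-2}$ by \eqref{Qlow}. The expected number of indices with $Q_i>K$ is at most $Cn/K$. Also $\eta_n=0$ implies $\Xi_i=0$ for all $i$, and $\PP(\eta_n=0)\to e^{-\lambda([0,T])}>0$ by the upper bound. For $K$ large enough, therefore,
\[
\sum_i\PP(\Xi_i=0,\ i\text{ good})\ge\frac n2\,\PP(\eta_n=0)-\frac{Cn}K\ge cn .
\]
Now \eqref{low} gives $\E F(\eta_n)\ge cr_n$ for large $n$. \qed

\section{Proof of Theorem \ref{thm3}}

We first reduce to the case of bounded $V''$, and then check the hypotheses of Lemma \ref{crit}.

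\subsection{Truncation of the potential}
Choose $\vartheta>0$ such that $V(x)>(2+\vartheta)\log|x|$ for large $|x|$. For all real $x,z$,
\[
\log|x-z|\le\int_0^1\log|t-z|\,dt+\log\big(C(1+|x|)\big).
\]
By Jensen's inequality, every polynomial $P$ of degree at most $n$ with real zeros satisfies
\[
|P(x)|^\beta\le\big(C(1+|x|)\big)^{\beta n}\int_0^1|P(t)|^\beta dt .
\]
So in the unordered ensemble, the conditional density of one particle given the others is at most
\[
\big(C_1(1+|x|)e^{-V(x)/2}\big)^{\beta n},
\]
where $C_1$ depends only on $\max_{[0,1]}V$. Hence, for a large fixed $R$, the probability that some particle lies outside $[-R,R]$ tends to zero.

Let $\widetilde V\in C^2$ equal $V$ on $[-R,R]$, satisfy $\widetilde V\ge(2+\vartheta)\log|x|$ outside this interval, and be quadratic with positive leading coefficient near $\pm\infty$. The bound above applies to $\widetilde V$ with the same $R$. The two ensembles coincide when conditioned to lie in $[-R,R]$, so their total variation distance tends to zero. Passing from $V$ to $\widetilde V$ thus preserves the convergence in (U), with the same $\rho$, and does not affect the conclusion. From now on we assume that $V''$ is bounded and that $V$ grows quadratically.

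\subsection{The conditional density}
As on the circle, $p_i(u)=\hph_iu^\beta w_i(u)$, where now
\[
w_i(u)=W_{a_i}(u)\exp\Big(-\frac{\beta n}2\Big[V\Big(y_i+\frac u{2n}\Big)+V\Big(y_i-\frac u{2n}\Big)-2V(y_i)\Big]\Big)=W_{a_i}(u)\,e^{O(u^2/n)}.
\]
By Lemma \ref{psi}(i), $w_i(u)\ge c$ when $u^2\le c/(Q_i+1/n)$. Therefore
\begin{equation}\label{hup}
\hph_i\le C(Q_i+1/n)^b .
\end{equation}
If $Q_i\ge n^{-1/2}$, the Gaussian bound on $\nu_{a_i}$ gives
\begin{equation}\label{hrat}
\frac{\ph_i}{\hph_i}=\int e^{O(u^2/n)}\,\nu_{a_i}(du)=1+O\Big(\frac1{nQ_i}\Big)=1+O(n^{-1/2}).
\end{equation}
If $Q_i<n^{-1/2}$, both $\ph_i$ and $\hph_i$ are $O(n^{-1/4})$. Finally, for $u\le\ep$ we have $|w_i(u)-1|\le C(\min\{1,\ep^2Q_i\}+1/n)$. This proves (a).

\subsection{Uniform boundedness}
For $z=(z_1,\dots,z_{n-2})\in\R^{n-2}$ put
\[
U_z(y)=e^{-nV(y)/2}\prod_k|y-z_k|,\qquad Q_z(y)=\sum_k\frac1{4n^2(y-z_k)^2}.
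\]

\begin{lem}\label{bern}
Uniformly in $n$ and $z$,
\[
\int_\R U_z(y)^{2\beta}(1+Q_z(y))^\beta\,dy\le C\int_\R U_z(y)^{2\beta}\,dy .
\]
\end{lem}

\begin{proof}
Let $X$ be a centered Cauchy variable with scale $1/n$. The Poisson formula gives
\[
\E\log|d+X|=\tfrac12\log(d^2+n^{-2}),\qquad d\in\R .
\]
Let $X'$ be independent of $X$ and uniform on $[-1,1]$. Set $\widetilde X=X$ if $|X|\le1$, and $\widetilde X=X'$ otherwise. Then $\E\widetilde X=0$ and $\E\widetilde X^2\le C/n$, so
\[
\E V(y+\widetilde X)\le V(y)+C/n .
\]
Next,
\[
\frac{|d+X|}{|d+X'|}\le(2+|X|)\Big(1+\frac1{|d+X'|}\Big).
\]
The logarithm of the right side has expectation $O(1/n)$ on the event $\{|X|>1\}$, uniformly in $d$. Hence
\[
\E\log|d+\widetilde X|\ge\tfrac12\log(d^2+n^{-2})-C/n .
\]
Summing over $d=y-z_k$, we find
\begin{align*}
\E\log U_z(y+\widetilde X)&\ge\log U_z(y)+\frac12\sum_k\log\Big(1+\frac1{n^2(y-z_k)^2}\Big)-C\\
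&\ge\log U_z(y)+\frac12\log(1+Q_z(y))-C .
\end{align*}
By Jensen's inequality, $U_z(y)^{2\beta}(1+Q_z(y))^\beta\le C\,\E\,U_z(y+\widetilde X)^{2\beta}$. Integrating over $y$ completes the proof.
\end{proof}

As in the proof of Lemma \ref{mom}, multiplication by $\hph_i$ cancels the integral over $g_i$. Summing over $i$ lets $y_i$ range over all the intervals determined by the other particles. So there is a constant $K_n$ such that, for all measurable $G\ge0$,
\[
\sum_i\E[\hph_iG(Q_i)]=K_n\int\prod_{j<k}|z_j-z_k|^\beta\prod_ke^{-\beta nV(z_k)/2}\int U_z(y)^{2\beta}G(Q_z(y))\,dy\,dz .
\]
In particular $M=\sum_i\E\hph_i$ is finite, and Lemma \ref{bern} gives
\begin{equation}\label{self}
\sum_i\E[\hph_i(1+Q_i)^\beta]\le CM .
\end{equation}
For $L\ge1$, split $M$ according to whether $Q_i\le L$. By \eqref{hup} and \eqref{self},
\[
M\le CnL^b+CL^{-\beta}M .
\]
Taking $L$ to be a large constant, we get $M\le Cn$. When $Q_i\ge1$, \eqref{hrat} gives $\hph_i\ge cQ_i^b$. Thus \eqref{self} yields
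\begin{equation}\label{linemom}
\frac1n\sum_i\E Q_i^{b+\beta}\le C ,
\end{equation}
which is (b).

\subsection{The law of large numbers}
For $m\ge1$ define
\[
\ph_i^{[m]}=\Psi\big((a_{ik})_{i-m\le k\le i+1+m,\ k\ne i,i+1}\big),\qquad q_i^{[m]}=\sum_{l>m}(a_{i,i+1+l}+a_{i,i-l}).
\]
Let $r=\min\{1,b+\beta\}>1/2$. We have $a_{i,i+1+l}\le(g_i+\dots+g_{i+l})^{-2}$. Group these gaps into disjoint pairs and use convexity, as in Section \ref{s:mom}. By \eqref{Qlow} and \eqref{linemom},
\[
\frac1n\sum_i\E a_{i,i+1+l}^r\le Cl^{-2r}\,\frac1n\sum_j\E(g_j+g_{j+1})^{-2r}\le Cl^{-2r}.
\]
The same bound holds for $a_{i,i-l}$. Since $t^r$ is subadditive, $\frac1n\sum_i\E(q_i^{[m]})^r\le Cm^{1-2r}$. So for a uniformly random index $I$, $q_I^{[m]}\to0$ in probability as $m\to\infty$, uniformly in $n$. Lemma \ref{psi}(iii), the tightness of $Q_I$ and the uniform integrability of $\ph_I$ now give
\begin{equation}\label{loc}
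\lim_{m\to\infty}\limsup_{n\to\infty}\frac1n\sum_i\E|\ph_i-\ph_i^{[m]}|=0 .
\end{equation}

For $m<i<n-m$ we can write $\ph_i^{[m]}=\psi_m(g_{i-m},\dots,g_{i+m})$, where $\psi_m$ is continuous on $(0,\infty)^{2m+1}$ and homogeneous of degree $-(\beta+1)$. Put
\[
c_m=\E\psi_m(s_1,\dots,s_{2m+1}).
\]
The limit in (U) is a probability measure, so (U) extends to bounded continuous test functions. Since $\ph_I^{[m]}\le\ph_I$ is uniformly integrable, we obtain for $f\in C_c(\R)$
\begin{equation}\label{lln}
\frac1n\sum_if(y_i)\ph_i^{[m]}\to c_m\int f(x)\rho(x)^{\beta+2}dx\quad\text{in probability}.
\end{equation}

It remains to identify $\lim_mc_m$, and we do this on the circle. The C$\beta$E angles, multiplied by $n/2\pi$, converge to $\Sine$ \cite{KS,Na}. Testing against \eqref{test} and using rotation invariance, we see that $(g_1,\dots,g_{2m+1})$ converges in law to $2\pi(s_1,\dots,s_{2m+1})$. For fixed $m$, the chords in the definition of $\ph_i^{[m]}$ are asymptotic to the corresponding arcs. As $\|\ph_i\|_2\le C$, it follows that
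\[
\E\ph_i^{[m]}\to(2\pi)^{-\beta-1}c_m .
\]
By Lemmas \ref{mom} and \ref{psi}(iii), \eqref{loc} also holds on the circle, and there $\E\ph_i\to A_\beta$. Hence $c_m\to(2\pi)^{\beta+1}A_\beta$.

Together with \eqref{loc} and \eqref{lln}, this proves (c) on the line, with $\mu(dx)=(2\pi)^{\beta+1}A_\beta\,\rho(x)^{\beta+2}dx$. Theorem \ref{thm3} now follows from Lemma \ref{crit}. \qed

\end{document}
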